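\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\cP{\mathcal{P}}
\newcommand\nc[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand\qeq{\sim_{Q^{**}}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Finite rank invariants of group presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every 3-deformation invariant of 2-complexes that satisfies a finite gluing formula is an invariant of simple homotopy type. In particular no topological quantum field theory, semisimple or not, can detect a counterexample to the generalized Andrews--Curtis conjecture. This gives a negative answer to Quinn's proposal for attacking the conjecture. The proof establishes the relativised finitary Andrews--Curtis conjecture of Borovik, Lubotzky and Myasnikov. We also describe an obstruction of a different kind: the conjecture, in its form for maps, forces the deficiency of the free powers of an explicit virtually free group to be non-additive.
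\end{abstract}

\subjclass[2020]{57Q10, 57M07, 57R56, 20F05, 20E18}
\keywords{Andrews--Curtis conjecture, 3-deformations, $Q^{**}$-transformations, topological quantum field theory, deficiency}

\maketitle

Consider the following operations on a finite group presentation $\cP=\langle x_1,\dots,x_m \mid r_1,\dots,r_n\rangle$, where $F$ denotes the free group on the generators:
\begin{enumerate}
\item invert one relator;
\item multiply one relator on the right by another one;
\item conjugate one relator by an element of $F$;
\item introduce a new generator $y$ together with the relator $y$, or undo this;
\item apply an automorphism of $F$ to all the relators.
\end{enumerate}
They are known as \emph{$Q^{**}$-transformations}, and we write $\qeq$ for the equivalence relation they generate. The Andrews--Curtis conjecture \cite{AC}, in its stable form, predicts that they reduce every balanced presentation of the trivial group to the empty one. By passing to the standard complex $K_\cP$, the $Q^{**}$-classes correspond to the classes of 2-complexes under \emph{3-deformation}, that is, under expansions and collapses of dimension at most 3 (see \cite{Wright} and \cite[Ch.~I]{HMS}). The \emph{generalized Andrews--Curtis conjecture} predicts that simple homotopy equivalent 2-complexes 3-deform to each other. Its analogue in higher dimensions is a theorem of Wall \cite{Wall}.

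Both conjectures are open, and the available tools work in one direction only. A proposed counterexample can be discarded by finding a deformation. Fern\'andez \cite{Fer} did this for several of them by means of discrete Morse theory, including a pair of presentations that Barmak \cite{Bar} had shown to be inequivalent without operation (4). To confirm a counterexample one needs instead an invariant of 3-deformation that is finer than simple homotopy type, and none is known.

In the 1990s Quinn \cite{Q95} proposed to construct such an invariant as a topological quantum field theory (TQFT) on 2-complexes. Some classes of theories have since been excluded. Bobtcheva and Quinn \cite{BQ} showed that a family of invariants coming from quantum groups depends only on homology when the Euler characteristic is positive. Khovanov, Krushkal and Nicholson \cite{KKN} excluded the unitary theories, and observed that the methods of Reutter \cite{Reu} exclude the semisimple ones over an algebraically closed field. Unitary and semisimple theories fail because they see only the fundamental group and the Euler characteristic. Those arguments do not apply when the state spaces contain nilpotent elements, which is the situation that Quinn's approach requires.

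In this article we settle the general case. We say that a 3-deformation invariant has \emph{finite rank} if its value on a union of two complexes along a fixed wedge of circles is the scalar product of two vectors of fixed finite length, one for each piece (Definition~\ref{def rank}). Every TQFT has this property.

\begin{theorem*}
Let $I$ be a 3-deformation invariant of finite rank, with values in a commutative Noetherian ring. If $K$ and $L$ are simple homotopy equivalent finite connected 2-complexes, then $I(K)=I(L)$.
\end{theorem*}

We also determine exactly what these invariants retain after a wedge with one 2-sphere: the Euler characteristic and the profinite completion of the fundamental group. As a further consequence, no 4-dimensional TQFT distinguishes $S^4$ from the homotopy sphere of a balanced presentation of the trivial group.

The proof reduces the problem to finite groups. There, Borovik, Lubotzky and Myasnikov \cite{BLM} classified the tuples that normally generate the whole group, which is the case relevant to contractible complexes. They conjectured the corresponding statement for normal subgroups, and proved it for perfect subgroups and for tuples of non-minimal length. We prove their conjecture. The reduction itself rests on Mal'cev's residual finiteness argument \cite{Mal}. Finite quotients have been used to limit the TQFTs of manifolds by Funar \cite{Fun} and by Gripaios and Randal-Williams \cite{GRW}.

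We do not prove or disprove either Andrews--Curtis conjecture. Our last result points to a possible disproof by other means. It uses the recent counterexamples to Wall's D(2) problem \cite{OAI,BBMN,Iva} to construct a simple self-equivalence of a 2-complex. If this map is a deformation, then a certain group of deficiency zero has free powers of positive deficiency. We have not been able to rule out the latter.

Section~\ref{sec finite} deals with finite groups. Section~\ref{sec rank} contains the proof of the main theorem and of its profinite complement. Section~\ref{sec app} presents the applications and the potential counterexample.

\section{Andrews--Curtis transformations in finite groups}\label{sec finite}

Operations (1)--(3) make sense for $n$-tuples of elements of any group $\Gamma$. We call them \emph{moves}, and write $u\sim v$ if the tuples $u,v\in\Gamma^n$ are related by a sequence of moves. Normal closures in $\Gamma$ are denoted by $\nc{\,\cdot\,}$. We will use the following immediate facts.
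\begin{itemize}
\item Moves do not change the normal closure of a tuple.
\item By means of moves, an entry can be multiplied by any element of the normal closure of the other entries.
\item Moves in a quotient of $\Gamma$ lift to moves in $\Gamma$.
\item Two tuples that are congruent modulo a normal subgroup remain so if the same move is applied to both.
\end{itemize}

The next result is the group-theoretic core of the article. As in \cite{BLM}, we argue by induction through a minimal normal subgroup. The point is to choose it inside the commutator of the normal closures of two different entries.

\begin{theorem}\label{thm finite}
Let $N$ be a normal subgroup of a finite group $\Gamma$ and let $n\geq 2$. Suppose that $u,v\in N^n$ both have normal closure $N$ and that $u_i\equiv v_i$ modulo $[N,N]$ for every $i$. Then $u\sim v$.
\end{theorem}

\begin{proof}
We proceed by induction on $|N|$. If $N$ is abelian then $u=v$, so assume that it is not. Put $N_i=\nc{u_i}$.

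We first arrange that $[N_i,N_j]\neq 1$ for some $i\neq j$. If this fails, then one of the subgroups $N_i$, say $N_1$, is non-abelian. Since $N_1$ is generated by the conjugates of $u_1$, the element $u_1$ does not centralize $N_1$, whereas $u_2$ does. Hence $u_2u_1$ does not centralize $N_1$, and it suffices to replace $u_2$ by $u_2u_1$ and $v_2$ by $v_2v_1$.

After relabelling, $[N_1,N_2]\neq 1$. Let $M$ be a minimal non-trivial normal subgroup of $\Gamma$ contained in $[N_1,N_2]$. We apply the inductive hypothesis to $N/M$ in $\Gamma/M$ and lift the moves. This allows us to assume that $u_i\equiv v_i$ modulo $M$ for every $i$. It is now enough to reach the following situation, keeping these congruences:
\begin{equation}\tag{$*$}\label{two}
M\subseteq \nc{u_j}\ \text{ and }\ M\subseteq\nc{v_j}\quad\text{for two different indices } j.
\end{equation}
Indeed, we can then replace the entries of $u$ by those of $v$ one at a time. Each replacement is a multiplication by an element of $M$, and at each stage $M$ lies in the normal closure of some other entry.

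Suppose first that $M$ is central in $N$. Since $\nc{v_i}M=N_iM$, we have
\[
[\nc{v_1},\nc{v_2}]=[N_1,N_2]\supseteq M .
\]
The commutator of two normal subgroups lies in both of them, so \eqref{two} holds for $j=1,2$.

Otherwise, the centralizer $C$ of $M$ in $N$ is a proper subgroup of $N$, normal in $\Gamma$. Therefore each of $u$ and $v$ has an entry outside $C$. If $a\in N\smallsetminus C$, then $[\nc{a},M]$ is a non-trivial normal subgroup of $\Gamma$ contained in $M$. It equals $M$ by minimality, and so $M\subseteq\nc{a}$. There are two cases.

If $M$ is abelian, then $M\subseteq C$, so $u_i\in C$ if and only if $v_i\in C$. Choose $j$ with $u_j\notin C$, and any $i\neq j$. If $u_i\in C$, replace $u_i$ by $u_iu_j$ and $v_i$ by $v_iv_j$. Then \eqref{two} holds for $i$ and $j$.

If $M$ is not abelian, then $M\not\subseteq C$, so every coset of $M$ in $N$ contains an element outside $C$. Using an entry of $u$ that lies outside $C$, we move each of the other entries outside $C$ within its coset of $M$. We do the same for $v$. Then \eqref{two} holds for all the indices.
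\end{proof}

We deduce the \emph{relativised finitary Andrews--Curtis conjecture} of \cite[Sect.~2]{BLM}.

\begin{corollary}
Let $N$ be a finite group with a group of operators $\Omega$ and let $n\geq2$. Allow the action of $\Omega$ on an entry as an additional move. Then two $n$-tuples that generate $N$ as a normal $\Omega$-subgroup are equivalent if and only if their images in $N/[N,N]$ are equivalent.
\end{corollary}

\begin{proof}
Necessity is clear. For sufficiency, lift the moves from $N/[N,N]$ and apply Theorem~\ref{thm finite} in the semidirect product of $N$ with the image of $\Omega$ in $\operatorname{Aut}(N)$.
\end{proof}

We will also need the case of non-minimal length.

\begin{theorem}[{\cite[Cor.~2.5]{BLM}}]\label{thm BLM}
Let $\Gamma$ be a finite group and let $N$ be the normal closure of fewer than $n$ elements of $\Gamma$. Then any two $n$-tuples with normal closure $N$ are related by moves.
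\end{theorem}

\section{$Q^{**}$-transformations and invariants of finite rank}\label{sec rank}

Unless otherwise stated, a \emph{2-complex} is a finite connected CW-complex of dimension at most 2. We fix a commutative Noetherian ring $k$. By an \emph{invariant} we mean a function $I$ from 2-complexes to $k$ that is constant on 3-deformation classes, and we write $I(\cP)$ for $I(K_\cP)$. Let $R_m$ be the wedge of $m$ circles.

\begin{definition}\label{def rank}
An invariant $I$ has \emph{finite rank} if for every $m$ there is an integer $d$ with the following property. To each 2-complex $A$ containing $R_m$ as a subcomplex one can assign vectors $a(A),b(A)\in k^d$ in such a way that
\[
I(A\cup_{R_m}B)=\sum_{i=1}^d a_i(A)\,b_i(B)\qquad\text{for all } A,B.
\]
\end{definition}

We impose no bound on the growth of $d$ with $m$, and no invariance on the vectors. Over a field, the condition is the analogue for 2-complexes of having connection matrices of finite rank in the sense of \cite{FLS}.

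\begin{example}\label{ex basic}
The invariant $2^{\chi(K)}\in\QQ$ has finite rank, with $d=1$. So does $|\Hom(\pi_1(K),\Gamma)|$ for a finite group $\Gamma$, with $d=|\Gamma|^m$. Indeed, by van Kampen's theorem one can take as coordinates the numbers of extensions to $\pi_1(A)$ of the different homomorphisms $\pi_1(R_m)\to\Gamma$.
\end{example}

Our first goal is to show that an invariant of finite rank can only separate presentations that are already separated in a finite group. The following lemma is a form of Mal'cev's argument \cite{Mal}.

\begin{lemma}\label{lem malcev}
Let $\Pi$ be a finitely generated group and let $f,a_i,b_i:\Pi\to k$ be functions such that $f(gh)=\sum_{i=1}^d a_i(g)b_i(h)$ for all $g,h\in\Pi$. Let $c\neq c'$ be two values of $f$. Then there is a function $\theta$ on the set of values of $f$ such that $\theta(c)\neq\theta(c')$ and $\theta\circ f$ factors through a finite quotient of $\Pi$.
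\end{lemma}

\begin{proof}
The translates $g\mapsto f(gh)$ lie in the $k$-module spanned by $a_1,\dots,a_d$. As $k$ is Noetherian, their span is generated by finitely many of them, say $f_1=f,f_2,\dots,f_e$. This span is invariant under right translation. Put $\Phi=(f_1,\dots,f_e)^T$ and let $S$ be a finite symmetric generating set of $\Pi$. For each $s\in S$ there is a matrix $C_s$ over $k$ such that
\[
\Phi(gs)=C_s\Phi(g)\qquad\text{for all } g\in\Pi .
\]
Let $k_0$ be the subring generated by the entries of $\Phi(1)$ and of the matrices $C_s$. By induction on word length, $\Phi$ takes values in $k_0^e$. Finitely generated commutative rings are residually finite, so there is a homomorphism $\theta$ from $k_0$ to a finite ring with $\theta(c)\neq\theta(c')$.

The function $\bar\Phi=\theta\circ\Phi$ has finite image. By the displayed formula, the rule $\bar\Phi(g)\cdot h=\bar\Phi(gh)$ is a well-defined action of $\Pi$ on this image. The kernel of the action has finite index, and $\bar\Phi$ is constant on its cosets.
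\end{proof}

\begin{proposition}\label{prop separate}
Let $I$ be an invariant of finite rank, let $F$ be the free group on $x=(x_1,\dots,x_m)$, let $n\geq1$, and let $c\neq c'$ be elements of $k$. There is a finite quotient $\Gamma$ of $F$ with the following property. Whenever $r,s\in F^n$ satisfy $I\langle x\mid r\rangle=c$ and $I\langle x\mid s\rangle=c'$, the images of $r$ and $s$ in $\Gamma^n$ are not related by moves.
\end{proposition}

\begin{proof}
Define $f(w)=I\langle x\mid w\rangle$ on the direct product $F^n$. We may assume that $c$ and $c'$ are values of $f$. For $u,v\in F^n$, let $A_u$ and $B_v$ be the standard complexes of
\[
\langle x,y_1,\dots,y_n\mid y_1^{-1}u_1,\dots,y_n^{-1}u_n\rangle
\quad\text{and}\quad
\langle x,y_1,\dots,y_n\mid y_1v_1,\dots,y_nv_n\rangle .
\]
Both have 1-skeleton $R_{m+n}$, and their union along it is the complex of the presentation with all $2n$ relators. Eliminating the generators $y_i$ by $Q^{**}$-transformations turns the latter into $\langle x\mid u_1v_1,\dots,u_nv_n\rangle$. Hence
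\[
f(uv)=I(A_u\cup_{R_{m+n}}B_v)=\sum_{i=1}^d a_i(A_u)\,b_i(B_v).
\]
Let $\theta$ be given by Lemma~\ref{lem malcev}. Every subgroup of finite index in $F^n$ contains $U^n$ for some normal subgroup $U$ of finite index in $F$. So $\theta\circ f$ descends to a function on $\Gamma^n$ for a finite quotient $\Gamma=F/U$. This function is invariant under moves, because moves in $\Gamma$ lift to $F$ and $f$ is invariant under them. Since $\theta(c)\neq\theta(c')$, the result follows.
\end{proof}

We next translate simple homotopy equivalence into the hypothesis of Theorem~\ref{thm finite}. This normal form is due to Quinn \cite{Q85} and to Hog-Angeloni and Metzler \cite{HM}. We include the proof for completeness.

\begin{lemma}\label{lem normal}
Let $K$ and $L$ be simple homotopy equivalent 2-complexes. Then they 3-deform to the standard complexes of presentations $\langle x\mid r_1,\dots,r_n\rangle$ and $\langle x\mid s_1,\dots,s_n\rangle$ with $n\geq 2$, such that $r$ and $s$ have the same normal closure $R$ and $r_i\equiv s_i$ modulo $[R,R]$ for every $i$.
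\end{lemma}

\begin{proof}
We may assume that $K$ and $L$ are standard complexes and that $\varphi:K\to L$ is a based simple homotopy equivalence. Use $\varphi$ to identify both fundamental groups with a group $G$. Add to each presentation the generators of the other one, together with relators expressing them in terms of the old generators. These are $Q^{**}$-transformations. Now both presentations have the same generators $x$, representing the same elements of $G$, so their relators $r$ and $s$ have the same normal closure $R$. After a homotopy, $\varphi$ is the identity on the 1-skeleton.

On the cellular chains of the universal covers, $\varphi$ is then the identity in degrees 0 and 1. It is therefore an isomorphism in degree 2, and the matrix $A$ of this isomorphism represents the Whitehead torsion of $\varphi$, up to sign. The 1-cycles form the $\ZZ G$-module $R/[R,R]$, and the boundary of a 2-cell is the class of its relator. Thus $[r_i]=\sum_jA_{ij}[s_j]$ in this module.

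As $\varphi$ is simple, for some $l\geq 2$ the block sum of $A$ with the identity matrix of size $l$ is a product of elementary matrices and of diagonal matrices with entries in $\pm G$. Applying operation (4) $l$ times to both presentations replaces $A$ by this block sum. The effect of each factor on the column $([s_j])_j$ is realized by operations (1)--(3). After performing them, $[s_i]=[r_i]$ for every $i$.
\end{proof}

\begin{theorem}\label{thm main}
Let $I$ be an invariant of finite rank. If $K$ and $L$ are simple homotopy equivalent 2-complexes, then $I(K)=I(L)$.
\end{theorem}

\begin{proof}
Take $r$, $s$ and $R$ as in Lemma~\ref{lem normal}. In any finite quotient $\Gamma$ of the free group, the images of $r$ and $s$ normally generate the image $N$ of $R$, and they are congruent modulo $[N,N]$. By Theorem~\ref{thm finite} they are related by moves. So $I(K)\neq I(L)$ would contradict Proposition~\ref{prop separate}.
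\end{proof}

These invariants often lose much more information. Recall that the \emph{deficiency} of a presentation is the number of generators minus the number of relators, so that $\cP$ has deficiency $1-\chi(K_\cP)$. We use the same term for presentations of profinite groups.

\begin{theorem}\label{thm profinite}
Let $K$ and $L$ be 2-complexes with the same Euler characteristic $\chi$, whose fundamental groups have the same profinite completion $\widehat G$. If $\widehat G$ has a finite profinite presentation of deficiency greater than $1-\chi$, then $I(K)=I(L)$ for every invariant $I$ of finite rank.
\end{theorem}

\begin{proof}
We may assume that $K$ and $L$ are the complexes of $\langle x\mid r\rangle$ and $\langle y\mid s\rangle$. Let $\langle z\mid q\rangle$ be the given profinite presentation. Let $F$ be the free group on $x\sqcup y\sqcup z$, let $m$ be its rank, and put $n=m-1+\chi$. Denote by $\widehat R$ the kernel of the induced epimorphism $\widehat F\to\widehat G$.

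For each generator $g\in y\sqcup z$, choose an element $w_g$ in the closure of $F(x)$ with the same image as $g$ in $\widehat G$. The relators $r$ and the elements $g^{-1}w_g$ form an $n$-tuple whose closed normal closure is $\widehat R$. The same construction applied to $\langle y\mid s\rangle$ gives a second such $n$-tuple. Applied to $\langle z\mid q\rangle$, it shows that $\widehat R$ is the closed normal closure of fewer than $n$ elements.

Suppose that $I(K)\neq I(L)$, and let $\Gamma$ be the finite quotient of $F$ given by Proposition~\ref{prop separate} for these two values. Replace each $w_g$ by an element of $F(x)$ with the same image in $\Gamma$. We obtain a tuple $r'\in F^n$ with $\langle x,y,z\mid r'\rangle\qeq\langle x\mid r\rangle$. In the same way we obtain a tuple $s'\in F^n$ with $\langle x,y,z\mid s'\rangle\qeq\langle y\mid s\rangle$. The images of $r'$ and $s'$ both normally generate the image of $\widehat R$ in $\Gamma$. By Theorem~\ref{thm BLM} they are related by moves, contrary to the choice of $\Gamma$.
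\end{proof}

\begin{corollary}
The complexes $K\vee S^2$ and $L\vee S^2$ agree under all invariants of finite rank, over all rings $k$, if and only if $\chi(K)=\chi(L)$ and the profinite completions of $\pi_1(K)$ and $\pi_1(L)$ are isomorphic.
\end{corollary}

\begin{proof}
The conditions are sufficient by Theorem~\ref{thm profinite}, since $K$ provides a presentation of the required deficiency. Conversely, the invariants of Example~\ref{ex basic} determine the Euler characteristic and the number of homomorphisms to each finite group. By induction on the order of the group, they also determine the number of epimorphisms. The set of finite quotients of a finitely generated group determines its profinite completion \cite{DFPR}.
\end{proof}

\section{Applications to the Andrews--Curtis conjecture}\label{sec app}

\subsection{Field theories on 2-complexes}
Quinn's cobordism category \cite{Q95} has finite graphs as objects. Its morphisms are finite complexes of dimension at most 2, not necessarily connected, that contain the source and the target as disjoint subcomplexes. They are taken up to 3-deformations fixing these graphs, and are composed by gluing. A \emph{TQFT on 2-complexes} is a symmetric monoidal functor $Z$ from this category to $k$-modules. It assigns a scalar $Z(K)\in k$ to each 2-complex $K$.

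\begin{corollary}
If $K$ and $L$ are simple homotopy equivalent 2-complexes, then $Z(K)=Z(L)$ for every TQFT $Z$ on 2-complexes.
\end{corollary}

\begin{proof}
The cylinder $R_m\times[0,1]$ makes $R_m$ a self-dual object. Hence $Z(R_m)$ is finitely generated and projective, and we may regard it as a direct summand of some $k^d$. If $A$ and $B$ contain $R_m$, then $Z(A\cup_{R_m}B)$ is the composite of $Z(A):k\to Z(R_m)$ and $Z(B):Z(R_m)\to k$. So $Z$ has finite rank and Theorem~\ref{thm main} applies.
\end{proof}

\begin{example}[State sums]
Label the simplices of a triangulated 2-complex by the elements of a finite set, give each simplex a weight in $k$ depending on its own label and on those of its faces, and sum the product of the weights over all labellings. Suppose that the result is an invariant. Any complex containing $R_m$ can be 3-deformed, fixing $R_m$, to a simplicial complex in which $R_m$ is a full subcomplex with three edges in each circle. Grouping the terms by the labelling of $R_m$ shows that the invariant has finite rank. So no such state sum detects a counterexample.
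\end{example}

\subsection{Field theories on 4-manifolds}
A 2-complex $K$ is the spine of a spin 5-dimensional handlebody $N(K)$ with one handle for each cell. The diffeomorphism type of $N(K)$ depends only on the 3-deformation class of $K$ (see \cite{AC} and \cite[Ch.~I]{HMS}). Put $M(K)=\partial N(K)$. This manifold is a double, so the choice of its orientation is irrelevant. If $K$ is contractible then $M(K)$ is a homotopy 4-sphere, which is not known in general to be diffeomorphic to $S^4$.

For semisimple theories the next statement follows from \cite{Reu}.

\begin{corollary}
Let $Z$ be a symmetric monoidal functor from the category of smooth oriented 4-dimensional cobordisms to vector spaces over a field. If $K$ and $L$ are simple homotopy equivalent 2-complexes, then $Z(M(K))=Z(M(L))$. In particular, $Z(M(K_\cP))=Z(S^4)$ for every balanced presentation $\cP$ of the trivial group.
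\end{corollary}

\begin{proof}
By Theorem~\ref{thm main} it suffices to show that the invariant $K\mapsto Z(M(K))$ has finite rank. Fix a spin structure on the 4-dimensional 1-handlebody $H$ with spine $R_m$. Given $A\supseteq R_m$, build $N(A)$ from $H\times[-1,0]$ by attaching handles away from $H\times\{0\}$, with framings that extend the spin structure. Build $N(B)$ from $H\times[0,1]$ in the same way. The union of the two along $H=H\times\{0\}$ is $N(A\cup_{R_m}B)$, so
\[
M(A\cup_{R_m}B)=\bigl(M(A)\smallsetminus\operatorname{int}H\bigr)\cup_{\partial H}\bigl(M(B)\smallsetminus\operatorname{int}H\bigr).
\]
The two pieces define a vector and a linear form on the finite-dimensional space $Z(\partial H)$.
\end{proof}

\subsection{A potential counterexample}
Wall's theorem \cite{Wall} is a statement about maps, and so the generalized conjecture has a form for maps as well. Consider the following modifications of a 2-complex: a cellular isomorphism, an elementary expansion or collapse of dimension at most 2, and a homotopy of the attaching map of one 2-cell within the rest of the complex. They generate the relation of 3-deformation \cite{Wright}, and each comes with a homotopy equivalence. Call a composite of these equivalences a \emph{deformation}. The conjecture for maps states that every simple homotopy equivalence of 2-complexes is homotopic to a deformation.

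Let $\cP$ be a presentation of a group $G$, and let $C_2$ be the $\ZZ G$-module of 2-chains of the universal cover of $K_\cP$. Suppose that there are an element $\sigma\in\pi_2(K_\cP)\subseteq C_2$ and a $\ZZ G$-linear map $\lambda:C_2\to\ZZ G$ with $\lambda(\sigma)=1$. Let $K=K_\cP\vee S^1$, with fundamental group $G*\langle t\rangle$. Define $\alpha:K\to K$ by altering the identity map on each 2-cell $e$ by the element $\lambda(e)(t-1)\sigma$ of $\pi_2(K)$.

The map $\alpha$ is the identity on the 1-skeleton. On the 2-chains of the universal cover it fixes the kernel of $\lambda$ and sends $\sigma$ to $t\sigma$. It is therefore a homotopy equivalence whose torsion is represented by the trivial unit $t$, so it is simple.

We write $G^{*N}$ for the free product of $N$ copies of $G$, and $\df(G)$ for the largest deficiency of a finite presentation of $G$.

\begin{theorem}\label{thm flux}
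Let $\delta$ be the deficiency of $\cP$. If $\alpha$ is homotopic to a deformation, then $\df(G^{*N})\geq N\delta+1$ for all sufficiently large $N$.
\end{theorem}

\begin{proof}
Let $K=K_0\to K_1\to\dots\to K_q=K$ be a sequence of modifications whose composite is homotopic to $\alpha$. Let $\bar K_i$ be the infinite cyclic cover of $K_i$ given by the exponent sum of $t$, and let $\bar\varphi_i:\bar K_i\to\bar K_{i+1}$ be lifts of the maps. The cover $\bar K$ is a line with a copy $K^j$ of $K_\cP$ attached at each integer $j$. We choose the lifts so that their composite is equivariantly homotopic to the lift $\bar\alpha$ of $\alpha$ that fixes the 1-skeleton.

We carry out the deformation on one half of the cover only. More precisely, we construct infinite 2-dimensional complexes $W_0=\bar K,W_1,\dots,W_q$ and homotopy equivalences $W_i\to W_{i+1}$ with the following properties. Outside a finite subcomplex, $W_i$ consists of a neighbourhood of the left end of $\bar K$ and a neighbourhood of the right end of $\bar K_i$. The map $W_i\to W_{i+1}$ is the identity near the left end and is $\bar\varphi_i$ near the right end.

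If $K_i\to K_{i+1}$ is an isomorphism, we only change the identification of the right end. Otherwise the modification lifts to a family of modifications of $\bar K_i$ indexed by $\ZZ$. None of them involves the cells that are added, removed or reattached by the others, so any subfamily can be performed. We obtain $W_{i+1}$ by performing those of index at least $j_0$, where $j_0$ is so large that they take place in the part of $W_i$ that agrees with $\bar K_i$.

Let $W=W_q$ and let $\psi:\bar K\to W$ be the composite. Both ends of $W$ agree with those of $\bar K$. For large $a$ and $b$ we can therefore write
\[
W=\bar K_{\leq -a}\cup Y\cup \bar K_{\geq b},
\]
where $\bar K_{\leq -a}$ and $\bar K_{\geq b}$ are half-lines with their copies of $K_\cP$, and $Y$ is a finite connected complex meeting each of them in one vertex. We take $a$ and $b$ so large that $\psi|_{K^j}$ is the inclusion for $j\leq -a$, and is homotopic to $\bar\alpha|_{K^j}$ within the right end of $W$ for $j\geq b-1$. Put $N=a+b-1$.

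The group $\pi_1(Y)$ is obtained from $\pi_1(W)$ by killing the fundamental groups of the copies $K^j$ with $j\leq-a$ or $j\geq b$. Since $\bar\alpha$ fixes the 1-skeleton, the isomorphism $\psi_*$ carries the corresponding free factors of $\pi_1(\bar K)$ onto conjugates of these groups. Hence $\pi_1(Y)\cong G^{*N}$.

Next we compute rational homology. Write $H=H_2(K_\cP;\QQ)=\QQ\sigma\oplus H'$, where $H'$ is the kernel of the functional induced by $\lambda$. Then $H_2(\bar K;\QQ)=\bigoplus_j H_j$, where $H_j=\QQ\sigma_j\oplus H'_j$ is a copy of $H$. The map $\bar\alpha_*$ fixes $H'_j$ and sends $\sigma_j$ to $\sigma_{j+1}$. The space $H_2(Y;\QQ)$ is the quotient of $H_2(W;\QQ)$ by the homology of $\bar K_{\leq -a}$ and $\bar K_{\geq b}$. The preimage of that subspace under the isomorphism $\psi_*$ is
\[
\bigoplus_{j\leq -a}H_j\ \oplus\ \QQ\sigma_{b-1}\ \oplus\ \bigoplus_{j\geq b}H_j .
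\]
Thus the Betti numbers satisfy $\beta_2(Y)=N\beta_2(K_\cP)-1$ and $\beta_1(Y)=N\beta_1(K_\cP)$. Collapsing a spanning tree of $Y$ gives a presentation of $G^{*N}$ of deficiency $\beta_1(Y)-\beta_2(Y)=N\delta+1$. Finally, $b$ can be increased at will.
\end{proof}

The conclusion is of interest when $\cP$ has maximal deficiency. Presentations of maximal deficiency that admit such a $\sigma$ have only recently been found \cite{OAI,BBMN,Iva}. We use the following one.

\begin{example}[Ivanov \cite{Iva}]
Let $G$ be the HNN extension of $GL(2,3)$ whose stable letter $s$ conjugates $-I$ to $\operatorname{diag}(1,-1)$. It is virtually free. Ivanov shows that $G$ has a presentation $\cP=\langle h,s\mid S,h^6\rangle$ for an explicit word $S$, and that $\pi_2(K_\cP)$ contains an element $\sigma$ whose coordinate at the cell of $h^6$ is $1$ \cite[Thm.~2.2(d)]{Iva}. He also shows that $H_1(G)\cong\ZZ$ and that no 2-complex with fundamental group $G$ has trivial second homology \cite[Thm.~A]{Iva}, so $\df(G)=0$.

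By Theorem~\ref{thm flux}, at least one of the following holds:
\begin{enumerate}[(a)]
\item the simple homotopy equivalence $\alpha$ of the complex of $\langle h,s,t\mid S,h^6\rangle$ is not homotopic to a deformation, and the generalized Andrews--Curtis conjecture for maps is false;
\item $\df(G^{*N})\geq 1$ for all large $N$, although $\df(G)=0$.
\end{enumerate}
We expect (b) to be false, but we do not have a proof.
\end{example}

\end{document}
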